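\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Resonances for polygons and smoothed conic surfaces]{Resolvent kernel and scattering resonances for polygons and smoothed conic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a non-trapping flat surface with Euclidean ends and finitely many cone points, no three of them collinear. Let $X_\eps$ be obtained by smoothing the cone points at scale $\eps$. The main example is the double of the exterior of a convex polygon, with sharp or rounded corners. We construct the resolvent kernel exactly and show that the resonances in an arbitrary logarithmic neighbourhood of the real axis are the zeros of a Fredholm determinant. We compute its asymptotics uniformly up to frequencies of order $1/\eps$.

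As a consequence we find the distribution of Dirichlet and Neumann resonances in logarithmic regions for every convex polygon. A side of length $L$ produces a string of density $L/\pi$ along each curve $\Im\la=-(m+\frac12)L^{-1}\log|\la|$, where $m$ is odd for the Dirichlet problem and even for the Neumann problem. These strings contain all but finitely many resonances of the region, and the resulting Weyl law has bounded remainder.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the resonances created by diffraction at corners. Let $X$ be a complete, connected, oriented flat surface with a finite set $P$ of cone points, of angles $\beta_p$. Outside a compact set, $X$ is assumed isometric to finitely many copies of the exterior of a disc in $\RR^2$. A \emph{segment} is a geodesic with no cone point in its interior. Let $E$ be the set of oriented segments joining cone points, and $E_p$ the set of those starting at $p$. We write $L_e$ for the length of $e\in E_p$, $\theta_e\in\RR/\beta_p\ZZ$ for its initial direction, and $\bar e$ for its reverse. We assume that $E\neq\emptyset$ and that
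\begin{itemize}
\item[(H1)] the segments with both endpoints in a given compact set have bounded length;
\item[(H2)] $\theta_e-\theta_f\not\equiv\pi \pmod{\beta_p}$ for all $e,f\in E_p$.
\end{itemize}
The first condition is non-trapping, and it implies that $E$ is finite. The second says that no three cone points are collinear. Both hold for the double of the exterior of a convex polygon, where $E$ is the set of oriented sides.

We also allow the cone points to be smoothed. For each $p$ let $Z_p$ be a connected surface without boundary which, outside a compact core, is the part $\{r>1\}$ of the cone of angle $\beta_p$. On the core the metric need only be bounded, measurable and uniformly positive. Let $X_\eps$ be $X$ with the $\eps$-disc about each $p$ replaced by the core of $Z_p$ scaled by $\eps$, and let $X_0=X$. Rounding the corners of a polygon with fixed Lipschitz profiles, and then doubling, gives such a family.

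Let $\Delta\geq0$ be the Friedrichs Laplacian of $X_\eps$. The resolvent $R(\la)=(\Delta-\la^2)^{-1}$ continues meromorphically from $\Im\la>0$ to $\Re\la>0$, see \cite{SZ1,DZ}, and its poles are the resonances.

For smooth strictly convex obstacles with pinched curvature, Sj\"ostrand and Zworski \cite{SZ2} proved that the resonances near the real axis lie in bands along cubic curves, with a Weyl law in each band. Corners bring resonances much closer to the axis. Burq \cite{Bu} found them on logarithmic curves for a single orbit trapped between a corner and an analytic convex obstacle. For conic manifolds and polygons, Baskin and Wunsch \cite{BW} obtained a logarithmic region free of resonances. Galkowski \cite{Ga} determined its generic width, using the trace formula of Ford and Wunsch \cite{FW}. The closest result to ours is that of Hillairet and Wunsch \cite{HW}. Working in all dimensions and with variable metrics, they describe, under non-degeneracy assumptions, the string nearest to the real axis. It comes from the longest geodesic between cone points. For logarithmic strings in potential scattering see \cite{DMW,Cu} and the references there.

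To our knowledge, the distribution of resonances in an arbitrary logarithmic region has remained open for polygons, even for a triangle. For a convex polygon the string of \cite{HW} belongs to the Neumann problem, because the leading Dirichlet diffraction coefficient vanishes along a side. It therefore does not locate any Dirichlet resonance.

Our approach is to build the resolvent kernel, with no error term, from the scattering solutions of the surfaces $Z_p$ at frequency $k=\eps\la$. High energy on $X_\eps$ may be low energy on $Z_p$, so these models are needed uniformly down to $k=0$. Let $S_p(k;\omega,\varphi)$ be the scattering amplitude of $Z_p$, normalized as in \eqref{defS}. At $k=0$ it equals $D_{\beta_p}(\omega-\varphi)$, where
\begin{equation}\label{defD}
D_\beta(\omega)=\frac{i}{\beta}\,
\frac{\sin(2\pi^2/\beta)}{\cos(2\pi^2/\beta)-\cos(2\pi\omega/\beta)}
\end{equation}
is the diffraction coefficient of the cone. We introduce three matrices indexed by $E\times\NN_0$. The first is block diagonal, with one block for each $p$:
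\[
\mathsf s_{(e,m),(f,n)}(k)=\frac{1}{m!\,n!}\,
\partial_\omega^m\partial_\varphi^nS_p(k;\theta_e,\theta_f),\qquad e,f\in E_p.
\]
The second, $\mathsf J$, is the permutation $(e,m)\mapsto(\bar e,m)$. The third, $\mathsf z(\la)$, is diagonal with entries
\begin{equation}\label{defz}
z_{e,m}(\la)=\sqrt{2\pi}\;m!\,(i\la L_e)^{-m-1/2}e^{i\la L_e},
\end{equation}
where the principal branch is used. We write ${\det}_N$ for the determinant over the indices with $m<N$.

\begin{theo}\label{thdet}
Given $\Lambda,K>0$ there are $\la_0,\eps_0>0$ and $N>\Lambda\max L_e$ with the following property. For $0\leq\eps\leq\eps_0$, the resonances of $X_\eps$ in
\begin{equation}\label{region}
\Omega=\{\la:\ \Re\la>\la_0,\ |\Im\la|<\Lambda\log|\la|,\ \eps|\la|<K\}
\end{equation}
are, with multiplicities, the zeros of a holomorphic function $d_\eps$ that satisfies
\begin{equation}\label{asym}
d_\eps(\la)={\det}_N\big(\Id-\mathsf s(\eps\la)\,\mathsf J\,\mathsf z(\la)\big)
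+O\Big(|\la|^{-1}\prod_{e\in E,\ m<N}\max(1,|z_{e,m}(\la)|)\Big).
\end{equation}
At most $Cr$ of these resonances have $|\la|\leq r$. All constants are uniform in $\eps$.
\end{theo}

We first state the consequence for polygons. No genericity of the angles or of the side lengths is required.

\begin{theo}\label{thpoly}
Consider the exterior of a convex polygon with side lengths $L_1,\dots,L_n$. Let $\mc M=\{1,3,5,\dots\}$ for the Dirichlet condition and $\mc M=\{0,2,4,\dots\}$ for the Neumann condition, and put
\[
\Sigma=\{(m+\tfrac12)/L_j:\ m\in\mc M,\ 1\leq j\leq n\}.
\]
Let $\sigma>0$, $\sigma\notin\Sigma$. Apart from finitely many, each resonance with $\Re\la\geq1$ and $\Im\la\geq-\sigma\log|\la|$ satisfies $\Im\la=-s\log|\la|+O(1)$ for some $s\in\Sigma$, $s<\sigma$. The number of resonances in this region with $\Re\la\leq r$, counted with multiplicity, is
\begin{equation}\label{weyl}
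\frac r\pi\sum_{j=1}^nL_j\;\#\{m\in\mc M:\ m+\tfrac12<\sigma L_j\}+O(1).
\end{equation}
Suppose moreover that there is a unique longest side, with length $L$ and adjacent interior angles $\vartheta_1,\vartheta_2$. Then the first Dirichlet string consists of simple resonances $\la_j$, $j\geq j_0$, and for some $\delta>0$
\begin{equation}\label{first}
L\la_j=\pi j+\frac\pi4-\frac i2\log\frac{2\pi(\pi j)^3}{c_1c_2}+O(j^{-\delta}),
\end{equation}
where $c_l=\mu_l^3\sin(\pi\mu_l)(1-\cos\pi\mu_l)^{-2}$ and $\mu_l=\pi/(2\pi-\vartheta_l)$.
\end{theo}

For general $X_\eps$ we put $\Sigma=\{(m+\frac12)/L_e:\ m\in\NN_0,\ e\in E\}$ and
\[
\mc I(\sigma)=\{(e,m):\ m+\tfrac12<\sigma L_e\}.
\]
Let $\tau(\sigma,k)$ be the principal minor of $\mathsf s(k)$ with index set $\mc I(\sigma)$, the empty minor being $1$.

\begin{theo}\label{thgen}
Let $\sigma>0$, $\sigma\notin\Sigma$. Let $I\subset[0,\infty)$ be a compact interval, possibly $\{0\}$, such that $\tau(\sigma',k)\neq0$ for all $\sigma'\leq\sigma$ and $k\in I$. There are $\la_0,\eps_0,C_0,\delta>0$ such that the following holds uniformly for $0\leq\eps\leq\eps_0$ and $\la_0\leq a\leq b$ with $[\eps a,\eps b]\subset I$.
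\begin{itemize}
\item[(i)] Each resonance with $a\leq\Re\la\leq b$ and $\Im\la\geq-\sigma\log|\la|$ lies in one of the bands
\[
\mc B_s=\{a\leq\Re\la\leq b,\ \big|\Im\la+s\log|\la|\big|\leq C_0\},
\qquad s\in\Sigma,\ s<\sigma.
\]
\item[(ii)] The number of resonances in $\mc B_s$ is $\frac{b-a}{2\pi}\sum L_e+O(1)$, where the sum is over those $e\in E$ for which $sL_e-\frac12\in\NN_0$.
\item[(iii)] Suppose that this sum involves only $e$ and $\bar e$, and that the endpoints of $e$ are distinct. Put $m=sL_e-\frac12$. Then the resonances in $\mc B_s$ are simple, and each is within $O(|\la|^{-\delta})$ of a solution of
\begin{equation}\label{quant}
z_{e,m}(\la)^2=\frac{\tau(s-0,\eps\la)}{\tau(s+0,\eps\la)}.
\end{equation}
Each solution in $\mc B_s$ is within that distance of exactly one resonance.
\end{itemize}
\end{theo}

\begin{remark}
For a rounded convex polygon, Theorem~\ref{thgen} holds for each boundary condition separately, with $m$ restricted to $\mc M$. We show in Section~\ref{secpoly} that $\tau(\sigma,0)$ never vanishes in this case. Hence the Weyl law of the sharp polygon persists for $\la_0\leq\Re\la\leq k_0/\eps$, for some $k_0>0$ depending on $\sigma$ and the profiles. Since $\tau$ is analytic in $k>0$, the theorem continues to apply beyond $k_0$, away from a discrete set of $k$. Equation \eqref{quant} then describes how a string bends when the wavelength reaches the size of the rounding.
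\end{remark}

\begin{remark}
We do not treat the regime $\eps|\la|\to\infty$. When the smoothing creates hyperbolic closed orbits, one expects the strings to level off there into horizontal rows like those of Ikawa \cite{Ik} and G\'erard \cite{Ge}. Such a transition was studied for small discs, formally and numerically, in \cite{RWW}. Our construction also uses the flatness of $X$ in an essential way.
\end{remark}

\begin{remark}
Exact expansions of Green functions over multiply diffracted paths are due to \v S\v tov\'\i\v cek \cite{St} for Aharonov--Bohm fluxes and to Hannay and Thain \cite{HT} for straight reflectors. Section~\ref{seckernel} sums an expansion of this kind by Fredholm theory, as is done for discs in \cite{GR}. Reading strings off the dominant terms of a determinant is the Newton polygon method, used for delta potentials on the line in \cite{DMW}.
\end{remark}

\section{Preliminaries}

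Constants $C$ are independent of $\la$ and $\eps$, while constants $C_\la$ may depend on both.

\subsection{Multiplicities}\label{secmult}
Comparing Laurent coefficients in $(\Delta-\la^2)R(\la)=\Id$ shows that the polar part of $R(\la)$ at a resonance $\la_*$ has the form
\begin{equation}\label{polar}
\sum_{j\geq1}(\la^2-\la_*^2)^{-j}(\Delta-\la_*^2)^{j-1}\Pi .
\end{equation}
Here the sum is finite, and $\Pi$ has finite rank and a symmetric kernel. The multiplicity of $\la_*$ is the rank of $\Pi$. Unique continuation holds in dimension two for bounded measurable coefficients \cite{Al}. Since a power of $\Delta-\la_*^2$ annihilates the range of $\Pi$, no non-zero element of that range vanishes on an open set. So the rank is unchanged if both variables of the kernel are restricted to a non-empty open set.

\subsection{Outgoing waves on a cone}
Let $\mc C$ be the Sommerfeld contour
\[
w(t)=2\arcsin\big(e^{-i\pi/4}t/\sqrt2\big),\qquad \cos w(t)=1+it^2,\qquad t\in\RR.
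\]
It runs from $-\pi/2+i\infty$ to $\pi/2-i\infty$, it is symmetric under $w\mapsto-w$, and $e^{|\Im w|}\leq2(1+t^2)$ on it. It is a graph of slope at most one over the imaginary axis, so
\begin{equation}\label{sep}
|\alpha+w-w'|\geq|\alpha|/\sqrt2\qquad\text{for }\alpha\in\RR,\ w,w'\in\mc C.
\end{equation}
For $\Re\la>0$ we set, in polar coordinates on the cone of angle $\beta$,
\[
\mc WF(r,\theta)=\int_{\mc C}F(\theta+w)\,e^{i\la r\cos w}\,dw .
\]
If $F(\omega)=e^{i\nu\omega}$, this is $\pi e^{i\pi|\nu|/2}H_{|\nu|}(\la r)e^{i\nu\theta}$, where $H_\nu$ is the Hankel function of the first kind. In particular the constant $F=i/4\pi$ gives the free outgoing Green function.

The plane wave on the cone, arriving from the direction $\varphi$, is
\begin{equation}\label{psi0}
\Psi^0(r,\theta;\varphi)=\frac{2\pi}\beta\sum_{\nu\in\frac{2\pi}\beta\ZZ}
e^{-i\pi|\nu|/2}J_{|\nu|}(\la r)\,e^{i\nu(\theta-\varphi)}.
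\end{equation}
It is entire in $\varphi$. Since $|J_\nu(z)|\leq|z/2|^\nu e^{|\Im z|}/\Gamma(\nu+1)$, it is bounded by $C\exp(C|\la|re^{|\Im\varphi|})$. Let $\varphi=\varphi_0+w$ with $\varphi_0\in\RR$ and $w\in\mc C$, and suppose that $\theta-\varphi_0\not\equiv\pm\pi\pmod\beta$. Then
\begin{equation}\label{somm}
\Psi^0(r,\theta;\varphi)=
\sum_{\substack{\alpha\equiv\theta-\varphi_0\ (\mathrm{mod}\ \beta)\\ |\alpha|<\pi}}
e^{-i\la r\cos(\alpha-w)}+\mc W[D_\beta(\cdot-\varphi)](r,\theta).
\end{equation}
For $w=0$ this is the formula of Sommerfeld and Carslaw \cite{Ca}. It follows from Poisson summation and Schl\"afli's integral
\[
e^{-i\pi\nu/2}J_\nu(z)=\frac1{2\pi}\int_{-\pi}^\pi e^{-iz\cos\alpha+i\nu\alpha}d\alpha
-\frac{\sin\pi\nu}\pi\int_0^\infty e^{iz\cosh s-\nu s}ds,\quad\Im z>0,
\]
after deforming the imaginary axis to $\mc C$. The poles of $D_\beta$ are simple and lie in $\pm\pi+\beta\ZZ$. By \eqref{sep} both sides of \eqref{somm} are therefore holomorphic in $w$ near $\mc C$, which gives the general case.

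\subsection{The model surfaces at low energy}
Let $Z=Z_p$ and $\beta=\beta_p$, and let $Z'$ be the union of the core and $\{1<r\leq3\}$. We match the Bessel solution \eqref{psi0} with a zero energy solution on $Z$, which here is a constant. Guillarmou and Hassell \cite{GH} use such a matching for the low energy resolvent in dimension at least three. The two-dimensional estimate we need has a short direct proof.

\begin{lem}\label{low}
Given $K$ there are $\eta\in(0,\pi/8)$ and $\kappa>0$ with the following property. For $0<|k|\leq K$, $|\arg k|\leq\eta$ and $\varphi\in\CC$, there is a solution of $(\Delta_Z-k^2)\Psi=0$, holomorphic in $(k,\varphi)$, such that
\begin{equation}\label{psi}
\Psi=\Psi^0+\pi\sum_\nu c_\nu(k,\varphi)\,e^{i\pi|\nu|/2}H_{|\nu|}(kr)e^{i\nu\theta}
\qquad\text{for }r\geq3.
\end{equation}
Here $\Psi^0$ is taken at frequency $k$. Moreover $\|\Psi\|_{H^1(Z')}\leq C\exp(Ce^{|\Im\varphi|})$ and
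\begin{equation}\label{cnu}
\sum_\nu|c_\nu(k,\varphi)e^{i\nu\omega}|\leq
C|k|^\kappa\exp\big(Ce^{|\Im\omega|}+Ce^{|\Im\varphi|}\big),\qquad\omega\in\CC.
\end{equation}
\end{lem}

\begin{proof}
Let $v_\nu$ be the Fourier coefficients of $v$ on $r=3$, and put $\ell_\nu=3kH'_{|\nu|}(3k)/H_{|\nu|}(3k)$. The outgoing problem on $Z'$ is given by the form
\[
\int_{Z'}\big(|\nabla v|^2-k^2|v|^2\big)-\beta\sum_\nu\ell_\nu|v_\nu|^2,\qquad v\in H^1(Z').
\]
As $\nu\to+\infty$ we have $H_\nu(z)\sim-i\pi^{-1}\Gamma(\nu)(2/z)^\nu$, uniformly for bounded $z$ with $|\arg z|\leq\pi/8$. Each $H_\nu$ has no positive zero and tends to infinity at $0$. So for $\eta$ small,
\begin{equation}\label{hank}
|H_{|\nu|}(3k)|^{-1}\leq C^{1+|\nu|}/\Gamma(|\nu|+1).
\end{equation}
The identity $zH_\nu'=-\nu H_\nu+zH_{\nu-1}$ gives $\ell_\nu=-|\nu|+O(1)$. Thus the problem is a holomorphic Fredholm family of index zero.

As $k\to0$ we have $\ell_\nu=-|\nu|+o(1)$ uniformly in $\nu$, and $\ell_0\sim1/\log|k|$. By the Poincar\'e inequality the form is then coercive, with constant $c/|\log|k||$. For $k>0$ we have $\Im\ell_\nu>0$. A null solution then has zero Cauchy data on $r=3$, and it vanishes by unique continuation. After decreasing $\eta$, the problem is thus invertible for all $k$ under consideration, with inverse of norm $O(1+|\log|k||)$.

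Let $\chi$ vanish near the core and equal $1$ for $r\geq2$. Put $\Psi_1=2\pi/\beta+\chi(\Psi^0-2\pi/\beta)$. Then
\[
(\Delta_Z-k^2)\Psi_1=-k^2(1-\chi)\frac{2\pi}\beta+[\Delta_Z,\chi]\Big(\Psi^0-\frac{2\pi}\beta\Big).
\]
By \eqref{psi0} this has $L^2$ norm at most $C|k|^{\min(2,2\pi/\beta)}\exp(Ce^{|\Im\varphi|})$. Let $v$ be the outgoing solution with this right hand side, and set $\Psi=\Psi_1-v$. The estimates follow from the bound on the inverse and \eqref{hank}, for any $\kappa<\min(2,2\pi/\beta)$.
\end{proof}

The scattering amplitude of $Z_p$ is
\begin{equation}\label{defS}
S_p(k;\omega,\varphi)=D_{\beta_p}(\omega-\varphi)+\sum_\nu c_\nu(k,\varphi)e^{i\nu\omega}.
\end{equation}
By \eqref{cnu} it extends continuously to $k=0$, together with its angular derivatives. Suppose that $\theta$ and $\varphi_0$ are real and that $\theta-\varphi_0$ stays a fixed distance away from $\pm\pi+\beta_p\ZZ$. Then \eqref{sep}, \eqref{cnu} and Cauchy's estimates give
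\begin{equation}\label{Sbound}
\big|\partial_\omega^m\partial_\varphi^nS_p\big(k;\theta+w(t),\varphi_0+w(t')\big)\big|
\leq C_{mn}\,e^{C(t^2+t'^2)}.
\end{equation}

From now on $k=\eps\la$, and we omit it from the notation. We write $\Psi_p$ for the solution of Lemma~\ref{low} on $Z_p$ scaled by $\eps$, with $\Psi_p=\Psi^0$ if $\eps=0$. Put $U_p(\cdot\,;\varphi)=\mc W[S_p(\cdot,\varphi)]$. If $r\geq3\eps$ and $r|\la|$ is large, the series in \eqref{defS} may be integrated term by term, and
\begin{equation}\label{split}
\Psi_p(r,\theta;\varphi_0+w)=
\sum_{\alpha\equiv\theta-\varphi_0,\ |\alpha|<\pi}e^{-i\la r\cos(\alpha-w)}
+U_p(r,\theta;\varphi_0+w).
\end{equation}
Under the same conditions, and uniformly in $\theta$ and $\varphi_0$,
\begin{equation}\label{Ubound}
|U_p(r,\theta;\varphi_0+w(t))|\leq C_\la(1+r)\,e^{-r\Im\la}\,e^{Ct^2}.
\end{equation}
Indeed, the poles of $D_{\beta_p}$ contribute Cauchy integrals over $\mc C$. Such an integral is bounded up to the contour by the $C^1$ and $L^1$ norms of its density.

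\subsection{Unfolding the surface}\label{secunfold}
The \emph{shadow rays} are the geodesics leaving a cone point $p$ in the directions $\theta_e\pm\pi$, $e\in E_p$. By (H2) they never meet $P$ again, and by (H1) they go to infinity. For each $e\in E$ choose an interior point $x_e$ of $e$ that is on no shadow ray. Choose a small disc $O_e$ centred at $x_e$ whose closure misses $P$ and the shadow rays, and let $O=\bigcup O_e$.

Let $V_p$ be the cone of angle $\beta_p$ with its apex and the slits $\{\theta=\theta_e,\ r\geq L_e\}$, $e\in E_p$, removed. The exponential map $\exp_p:V_p\to X\setminus P$ is a local isometry. If $e$ ends at $q$, then $\exp_p$ extends to the two sides of the corresponding slit. It maps them to the shadow rays leaving $q$ in the directions $\theta_{\bar e}\pm\pi$. By (H1) and compactness its fibres are finite, and we write $(\exp_p)_*v$ for the sum of $v$ over the fibres. Over each $O_e$ the map $\exp_p$ is a finite trivial covering.

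For $y\in\overline O$ let $E_p^y$ be the finite set of segments from $p$ to $y$, and use the notation $L_f,\theta_f$ for these too. We define $V_y$ and $\exp_y$ in the same way, with one slit for each segment from $y$ to $P$. As $y$ is on no shadow ray, $\theta_f\pm\pi$ stays a fixed distance away from $\theta_e$ for $f\in E_p^y$ and $e\in E_p$. In particular the rays in the directions $\theta_f\pm\pi$ miss $P$ as well.

A limit of segments that passes through a cone point has entry and exit directions differing by $\pm\pi$. If it starts in $P\cup\overline O$, it cannot reach a further cone point. By compactness we may therefore fix a small $\rho>0$ such that, for $p\in P\cup\overline O$ and $q\in P$, the preimage under $\exp_p$ of the $\rho$-disc about $q$ consists exactly of
\begin{itemize}
\item the punctured $\rho$-disc about the apex, if $p=q$;
\item one slit $\rho$-disc for each segment from $p$ to $q$, centred at the tip of its slit.
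\end{itemize}
We take $\rho$ small compared with all the lengths $L_f$, and $\eps_0<\rho/6$.

\subsection{Strategy}
We place an outgoing wave on each $V_p$ and push it forward to $X$. This creates jumps along the shadow rays, and the equation fails near the cone points. One linear equation on the amplitudes removes both defects. Its Fredholm determinant is $d_\eps$.

\section{Resolvent kernel on $X_\eps$}\label{seckernel}

In this section $\la$ lies in the connected set $\{|\la|>\la_0,\ |\arg\la|<\eta,\ \eps|\la|<K\}$, with $\la_0$ large. This set contains $\Omega$.

\subsection{Terms from the cone points}
Let $\mc H=L^2(\mc C,|dw|)^E$, with the bilinear pairing $\langle\psi,h\rangle=\sum_e\int_{\mc C}\psi_eh_e\,dw$. Put
\[
\Phi_f(w)=e^{i\la L_f(\cos w)/2}=e^{i\la L_f/2}e^{-\la L_ft^2/2}.
\]
Fix $y\in O$ and $h\in\mc H$. The amplitudes incident on $p$ are
\[
g_f=\Phi_fh_f\quad(f\in E_p),\qquad g_f=\frac i{4\pi}\Phi_f^2\quad(f\in E_p^y).
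\]
The outgoing amplitudes are $F_y=i/4\pi$ and
\[
F_p(\omega)=\sum_{f\in E_p\cup E_p^y}\int_{\mc C}S_p(\omega,\theta_f+w)\,g_f(w)\,dw
=F_p[h](\omega)+F_p^y(\omega).
\]
Here $F_p[h]$ collects the terms with $f\in E_p$. The function $F_p$ is holomorphic off the curves $\theta_f\pm\pi+\mc C$. Outside the $\rho/2$-discs about the cone points we set
\begin{equation}\label{ansatz}
G=\sum_{p\in P\cup\{y\}}(\exp_p)_*\mc WF_p .
\end{equation}
The integrals converge for large $\la_0$ by \eqref{Sbound}. We have $G=G^0+u[h]$, where
\[
u[h]=\sum_{p\in P}(\exp_p)_*\mc WF_p[h],
\]
and where $G^0$ is independent of $h$ and holomorphic in $\la$.

\subsection{Consistency}
We now require that the wave arriving along each segment be the one emitted at its other end:
\begin{equation}\label{match}
g_{\bar e}(w)=e^{i\la L_e\cos w}\,F_p(\theta_e+w),\qquad e\in E_p.
\end{equation}
For the segments starting at $y$ the same relation holds by definition.

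\begin{lem}\label{consistent}
If \eqref{match} holds, then $G$ extends to a solution of $(\Delta-\la^2)G=\delta_y$ on $X_\eps$ that is locally $H^1$ away from $y$.
\end{lem}

\begin{proof}
Define the incident waves
\[
I_f(r,\alpha)=\int_{\mc C}g_f(w)\,e^{-i\la r\cos(\alpha-w)}\,dw .
\]
They converge for $r\leq\rho$ and all real $\alpha$, and also for all $r$ when $\alpha$ is near $\pm\pi$.

Let $e$ be a segment from $p\in P\cup\{y\}$ to $q\in P$. The function $F_p$ is holomorphic in a strip about $\theta_e+\mc C$. For $\alpha=\theta-\theta_e$ small and $r\geq\rho/2$, the bound \eqref{Sbound} allows us to shift the contour, which gives
\[
\mc WF_p(r,\theta)=\int_{\mc C}F_p(\theta_e+w)\,e^{i\la r\cos(w-\alpha)}\,dw .
\]
Let $(r',\alpha')$ be polar coordinates about the tip of the slit, with $\alpha'\in(-\pi,\pi)$ measured from the direction of $\bar e$. Then $r\cos(w-\alpha)=L_e\cos w-r'\cos(\alpha'-w)$. By \eqref{match},
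\begin{equation}\label{slit}
\mc WF_p=I_{\bar e}(r',\alpha')
\end{equation}
near the slit and on the slit $\rho$-disc.

Consider first the annulus $\rho/2<r<\rho$ about $q$. We use the description of its preimages in Section~\ref{secunfold}, then \eqref{slit} and \eqref{split}. This gives
\[
G=\mc WF_q+\sum_{f}\ \sum_{\alpha\equiv\theta-\theta_f,\ |\alpha|<\pi}I_f(r,\alpha)
=\sum_f\int_{\mc C}g_f(w)\,\Psi_q(\cdot\,;\theta_f+w)\,dw,
\]
where $f$ runs over $E_q\cup E_q^y$. On the whole smoothed $\rho$-disc, $\Psi_q(\cdot\,;\theta_f+w(t))$ has $H^1$ norm at most $C_\la\exp(C(1+\rho|\la|)t^2)$. Since $\rho$ is small and $\la_0$ is large, the last integral converges there. It extends $G$ as a solution across the core.

Now consider points outside the $\rho/2$-discs. We have
\[
\mc WF_q=\sum_f\int_{\mc C} g_f(w)\,U_q(\cdot\,;\theta_f+w)\,dw .
\]
By \eqref{split} and \eqref{Ubound}, this solves the homogeneous equation off the rays $\theta=\theta_f\pm\pi$. Near such a ray it becomes a solution across the ray once we add the one-sided terms $I_f(r,\alpha)$ with $|\alpha|<\pi$ and $\alpha$ near $\pm\pi$. By \eqref{slit}, these are exactly the terms contributed to \eqref{ansatz} by the sides of the slits. Hence all jumps cancel. The only remaining singularity is that of $\mc WF_y$ at the apex of $V_y$, and it produces $\delta_y$.
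\end{proof}

\subsection{Exact resolvent}
For $e\in E_p$ put
\[
(Jh)_e=h_{\bar e},\qquad (Ah)_e=\Phi_e\,F_p[h](\theta_e+\cdot),\qquad
\mathbf b(y)_e=\Phi_e\,F_p^y(\theta_e+\cdot).
\]
Then \eqref{match} reads $(J-A)h=\mathbf b(y)$. The non-zero blocks of $A$ have kernels
\begin{equation}\label{kerA}
\Phi_e(w)\,S_p(\theta_e+w,\theta_f+w')\,\Phi_f(w'),\qquad e,f\in E_p.
\end{equation}
By \eqref{Sbound} they are Schwartz functions of $(t,t')$. So $A$ is a holomorphic family of trace class operators, and we define
\[
d_\eps(\la)=\det(\Id-JA(\la)).
\]
For $\Im\la\geq0$ we have $\|A\|=O(|\la|^{-1/2})$. Thus $J-A$ is invertible there, and its inverse is meromorphic.

Let $\Im\la>0$ and $h=(J-A)^{-1}\mathbf b(y)$. Push-forward by a local isometry does not increase $L^1$ norms, so $G\in L^1$ by \eqref{Ubound}. Interior estimates on the ends then give $G\in L^2$. By Lemma~\ref{consistent}, $G$ is the resolvent kernel. Analytic continuation yields
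\begin{equation}\label{exact}
R(\la)(x,y)=G^0(x,y)+u\big[(J-A)^{-1}\mathbf b(y)\big](x),\qquad x,y\in O.
\end{equation}
Every resonance is therefore a zero of $d_\eps$. The next result shows that in $\Omega$ no pole of $(J-A)^{-1}$ is lost in \eqref{exact}.

\begin{prop}\label{mult}
If $\la_0$ is large enough, the multiplicity of any $\la_*\in\Omega$ as a resonance equals its order as a zero of $d_\eps$.
\end{prop}

The proof is given in Section~\ref{secapp}.

\section{The determinant at high energy}\label{secdet}

We now prove Theorem~\ref{thdet}. Throughout, $\la\in\Omega$ and $B=\Lambda\max L_e$, so that $|e^{i\la L_e}|\leq|\la|^B$.

\subsection{Reduction to finite rank}
Let $A_N$ be defined by \eqref{kerA} with $S_p$ replaced by its Taylor polynomial of degree less than $N$ in each of $w$ and $w'$. The remainder vanishes to order $N$ at the origin. Substitute $t=|\la|^{-1/2}x$ and $t'=|\la|^{-1/2}x'$. By \eqref{Sbound}, each Schwartz seminorm of the kernel of $A-A_N$ is then $O(|\la|^{B-N/2})$. Hence, in trace norm,
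\begin{equation}\label{trunc}
\|A-A_N\|_1\leq C_N|\la|^{B-N/2},\qquad N\geq0 .
\end{equation}

For a trace class operator $Y$ put $\Theta(Y)=\det(\Id+|Y|)$. We use the standard inequalities $\Theta(Y+Y')\leq\Theta(Y)e^{\|Y'\|_1}$ and
\[
|\det(\Id+Y)-\det(\Id+Y')|\leq\|Y-Y'\|_1\sup_{0\leq s\leq1}\Theta\big(sY+(1-s)Y'\big).
\]
Fix an integer $N_0>2B$. For $N\geq N_0$, every convex combination of $JA$ and $JA_N$ differs from $JA_{N_0}$ by $O(1)$ in trace norm. The operator $JA_{N_0}$ has rank at most $N_0|E|$ and norm $O(|\la|^B)$. So the supremum is $O(|\la|^{BN_0|E|})$, with an exponent that does not depend on $N$. By \eqref{trunc} we can fix $N$ so large that
\begin{equation}\label{finite}
d_\eps=\det(\Id-JA_N)+O(|\la|^{-1}).
\end{equation}

\subsection{Leading term}
On polynomials of degree less than $N$ consider the bilinear form
\[
(Q,Q')\longmapsto\int_{\mc C}Q(w)Q'(w)\,e^{i\la L_e\cos w}\,dw .
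\]
Its odd moments vanish. By Laplace's method its even moments are those of the Gaussian $e^{i\la L_e}e^{-i\la L_ew^2/2}$ on the line $e^{-i\pi/4}\RR$, up to factors $1+O(|\la|^{-1})$. Monic orthogonal polynomials $Q_{e,m}$ therefore exist for large $\la$, and after rescaling they are $O(|\la|^{-1})$ perturbations of the Hermite polynomials. More precisely, $Q_{e,m}$ has the parity of $m$, the coefficients of $Q_{e,m}-w^m$ are $O(|\la|^{-1})$, and
\[
\tilde z_{e,m}:=\int_{\mc C}Q_{e,m}^2\,e^{i\la L_e\cos w}\,dw=z_{e,m}\big(1+O(|\la|^{-1})\big).
\]

Let $\phi_{e,m}\in\mc H$ equal $\Phi_eQ_{e,m}$ in the component $e$ and zero in the others. Re-expanding the Taylor polynomials in the $Q_{e,m}$ gives
\[
A_N=\sum\tilde{\mathsf s}_{(e,m),(f,n)}\,\phi_{e,m}\langle\phi_{f,n},\cdot\rangle,
\qquad\tilde{\mathsf s}=\mathsf s(\eps\la)+O(|\la|^{-1}).
\]
The matrix of the pairings $\langle\phi_{f,n},J\phi_{e,m}\rangle$ is $\mathsf J\tilde{\mathsf z}$. Hence $\det(\Id-JA_N)={\det}_N(\Id-\tilde{\mathsf s}\mathsf J\tilde{\mathsf z})$. For a set of indices $\mc I$ write $z^{\mc I}=\prod_{(e,m)\in\mc I}z_{e,m}$. The expansion in principal minors is
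\begin{equation}\label{minors}
{\det}_N(\Id-\mathsf s\mathsf J\mathsf z)=
\sum_{\mc I}(-1)^{|\mc I|}\det(\mathsf s\mathsf J)_{\mc I}\;z^{\mc I}.
\end{equation}
Passing to $\tilde{\mathsf s}$ and $\tilde{\mathsf z}$ changes each term by $O(|\la|^{-1}|z^{\mc I}|)$. Together with \eqref{finite}, this proves \eqref{asym}.

It follows that $|d_\eps|\leq|\la|^C$ in $\Omega$, and that $d_\eps=1+O(\la^{-1/2})$ on the real axis. Apply these bounds with larger values of $\Lambda$ and $K$. By Jensen's formula, a disc of radius $2\Lambda\log x$ centred at a large real point $x\leq K/\eps$ contains $O(\log x)$ zeros. Covering $\Omega$ by such discs gives the bound $Cr$. With Proposition~\ref{mult}, Theorem~\ref{thdet} is proved.

\section{Distribution of resonances}

\subsection{Logarithmic strings}
We prove Theorem~\ref{thgen} by applying Theorem~\ref{thdet} with $\Lambda>\sigma$ and $K>2\max I$. The functions $\tau(\sigma',\cdot)$, $\sigma'\leq\sigma$, are finite in number. They are continuous on the sector of Lemma~\ref{low}, including its vertex. So near $I$ they are bounded away from zero and have bounded continuous logarithms. Since $\arg\la=O(|\la|^{-1}\log|\la|)$, this applies at $k=\eps\la$ once $\la_0$ is large.

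From \eqref{defz} we have, with constants $c_{e,m}>0$,
\begin{equation}\label{size}
|z_{e,m}|=c_{e,m}\exp\big(-L_e(\Im\la+s\log|\la|)\big),\qquad s=(m+\tfrac12)/L_e.
\end{equation}
Suppose that $-\sigma\log|\la|\leq\Im\la\leq0$ and that $|\Im\la+s\log|\la||\geq C_0$ for all $s\in\Sigma$. Put $\sigma'=-\Im\la/\log|\la|$. If $C_0$ is large, then $|z_{e,m}|$ is large for $(e,m)\in\mc I(\sigma')$ and small for all other indices. The set $\mc I(\sigma')$ is invariant under $\mathsf J$, which acts on it by $|\mc I(\sigma')|/2$ transpositions. So \eqref{asym} and \eqref{minors} give
\begin{equation}\label{dom}
d_\eps=(-1)^{|\mc I(\sigma')|/2}\,\tau(\sigma',\eps\la)\,z^{\mc I(\sigma')}
\big(1+O(e^{-cC_0})+O(|\la|^{-1})\big).
\end{equation}
Fix $C_0$, and then $\la_0$, so that the two errors add up to less than $\frac12$. This proves (i).

For (ii), let $f=d_\eps/z^{\mc I(s-0)}$ and apply the argument principle to $\mc B_s$. By \eqref{dom}, the argument of $f$ changes by $O(1)$ along the upper edge. Along the lower edge, from left to right, it changes by $(b-a)\sum L_e+O(1)$. On any disc of fixed radius about an upper corner, $f$ is bounded, by \eqref{asym} and \eqref{size}. At the corner itself $|f|$ is bounded below. Jensen's formula then bounds both the number of zeros near each vertical side and, in the usual way, the change of argument along that side. This proves (ii).

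For (iii), \eqref{size} shows that near $\mc B_s$ every $|z_{f,n}|$ other than $|z_{e,m}|=|z_{\bar e,m}|$ is at least $|\la|^\delta$ or at most $|\la|^{-\delta}$, for some $\delta\in(0,1)$. So only four terms of \eqref{minors} matter. Two of them adjoin just one of $(e,m)$ and $(\bar e,m)$ to $\mc I(s-0)$. Such a term is the minor of $\mathsf s$ with rows $\mc I$ and columns $\mathsf J\mc I$. Since the endpoints of $e$ are distinct, its blocks at those endpoints are not square, and it vanishes. What remains is
\[
\pm f=\tau(s-0,\eps\la)-\tau(s+0,\eps\la)\,z_{e,m}^2+O(|\la|^{-\delta}).
\]
Cauchy's estimate in the sector gives $\partial_\la\tau(s\pm0,\eps\la)=O(|\la|^{-1})$. The logarithmic derivative of $z_{e,m}^2\tau(s+0,\eps\la)/\tau(s-0,\eps\la)$ is therefore $2iL_e+O(|\la|^{-1})$. Statement (iii) follows from Rouch\'e's theorem.

\subsection{Convex polygons}\label{secpoly}
Let $X$ be the double of the exterior of a convex polygon. A vertex of interior angle $\vartheta$ gives a cone angle $\beta=4\pi-2\vartheta\in(2\pi,4\pi)$, and its two sides leave in the directions $0$ and $\beta/2$. By convexity, a segment crosses the boundary of the polygon at most once, and the only segments joining vertices are the sides. Thus (H1) and (H2) hold.

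Let $\iota$ be the involution of $X_\eps$ that exchanges the two copies. It acts by $\theta\mapsto-\theta$ at each vertex, and $S_p(-\omega,-\varphi)=S_p(\omega,\varphi)$. Put $\check h(w)=h(-w)$. This map commutes with $A$ and $J$, and
\[
u[\check h]=u[h]\circ\iota,\qquad\mathbf b(\iota y)=\check{\mathbf b}(y).
\]
The Neumann and Dirichlet kernels are $R(x,y)\pm R(x,\iota y)$. They are thus given by \eqref{exact} with $\mc H$ replaced by its even or odd subspace. Section~\ref{secdet} and the proof of Proposition~\ref{mult} apply unchanged on each subspace, and $Q_{e,m}$ has the parity of $m$. Theorems~\ref{thdet} and~\ref{thgen} therefore hold for each boundary condition, with $m$ restricted to $\mc M$. It remains to check that the minors do not vanish.

\begin{lem}\label{nonzero}
For a convex polygon and either boundary condition, $\tau(\sigma,0)\neq0$ for every $\sigma$.
\end{lem}

\begin{proof}
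The minor is a product over the vertices, so fix one vertex. Put $\mu=2\pi/\beta\in(\frac12,1)$ and
\[
W_1(\xi)=\frac{\sinh(\pi(1-\mu)\xi)}{\sinh\pi\xi},\qquad
W_2(\xi)=\frac{\sinh(\pi\mu\xi)}{\sinh\pi\xi}.
\]
Then $0<W_1<W_2$ on $\RR$. Recall the classical integral
\[
\int_\RR\frac{\sinh a\xi}{\sinh\pi\xi}\,e^{x\xi}\,d\xi=\frac{\sin a}{\cos x+\cos a},
\qquad|a|+|x|<\pi .
\]
Together with \eqref{defD} it gives, for small $\omega$,
\[
D_\beta(\omega)=-\frac i\beta\int_\RR W_1\,e^{\mu\omega\xi}\,d\xi,\qquad
D_\beta(\omega\pm\beta/2)=\frac i\beta\int_\RR W_2\,e^{\mu\omega\xi}\,d\xi .
\]

Let $L\geq L'$ be the lengths of the two sides at the vertex. Let $\mc P$ be the real span of the monomials $\xi^m$ with $m\in\mc M$ and $m+\frac12<\sigma L$. Define $\mc P'\subset\mc P$ in the same way using $L'$. Up to non-zero factors in its rows and columns, the block of $\mathsf s(0)$ is the matrix of the real quadratic form
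\[
(Q,Q')\longmapsto\int_\RR\big((Q^2+Q'^2)\,W_1-2QQ'\,W_2\big)\,d\xi
\qquad\text{on }\mc P\oplus\mc P'.
\]
This form is positive definite on $\{Q'=0\}$ and negative definite on $\{Q=Q'\}$. These two subspaces have dimensions $\dim\mc P$ and $\dim\mc P'$, which add up to the total dimension. So the form is non-degenerate.
\end{proof}

We can now apply Theorem~\ref{thgen} with $\eps=0$ and $I=\{0\}$. Each side occurs twice in $E$, and only finitely many resonances of the region have $\Re\la\leq\la_0$. This gives the first assertion of Theorem~\ref{thpoly} and \eqref{weyl}.

For the last assertion take $s=3/(2L)$ and $m=1$. Then $\tau(s-0,0)=1$. At the two ends of the longest side, \eqref{defD} gives $-D_\beta''(0)=ic_l/2\pi$. Hence $\tau(s+0,0)=-c_1c_2/4\pi^2$, and \eqref{quant} becomes
\[
e^{2i\la L}=\frac{2\pi i\,(\la L)^3}{c_1c_2}.
\]
Taking logarithms gives \eqref{first}, and Theorem~\ref{thpoly} is proved.

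\section{Appendix: proof of Proposition~\ref{mult}}\label{secapp}

We first show that the null vectors of $J-A$ and of its transpose are visible in $O$.

\begin{lem}\label{visible}
Let $\la\in\Omega$, with $\la_0$ large.
\begin{itemize}
\item[(a)] If $(J-A)h=0$ and $u[h]=0$ on $O$, then $h=0$.
\item[(b)] If $(J-A)^T\psi=0$ and $\langle\psi,\mathbf b(y)\rangle=0$ for all $y\in O$, then $\psi=0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose that $\|h\|=1$, and fix $e\in E_p$. On $O_e$ we have a finite sum $u[h]=\sum_je^{i\la r_j}a_j$, with one term for each sheet of the maps $\exp_q$. Here $(r_j,\theta_j)$ are the polar coordinates on that sheet, and
\[
a_j=\int_{\mc C}F_q[h](\theta_j+w)\,e^{-\la r_jt^2}\,dw .
\]
The angles $\theta_j$ stay away from the directions of the shadow rays. By \eqref{Sbound}, all derivatives of $a_j$ are therefore $O(|\la|^B)$.

The gradients $\nabla r_j$ are pairwise distinct at each point $x\in\overline O_e$. Indeed, a segment from $P$ to $x$ is determined by its direction at $x$. Let $j=0$ be the sheet that contains $e$. Let $\chi\in C_c^\infty(O_e)$ be non-negative and equal to $1$ near $x_e$. Then
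\[
0=\int\chi\,\overline{a_0}\,e^{-i\la r_0}u[h]
=\int\chi|a_0|^2+\sum_{j\neq0}\int\chi\,\overline{a_0}\,a_j\,e^{i\la(r_j-r_0)} .
\]
The exponentials are polynomially bounded in $\Omega$, and their phases are non-stationary. Repeated integration by parts shows that the last sum is $O(|\la|^{-\infty})$. By interpolation, all derivatives of $a_0$ at $x_e$ are $O(|\la|^{-\infty})$.

Write $F=F_p[h]$. Laplace's method gives constant coefficient differential operators $\mc L_j$ in $\theta$ such that, for every $M$,
\[
a_0=\Big(\frac{2\pi}{i\la r}\Big)^{1/2}
\Big(F(\theta)+\sum_{1\leq j<M}(\la r)^{-j}\mc L_jF(\theta)+O(|\la|^{B-M})\Big).
\]
This expansion may be differentiated in $\theta$. Consequently, if all derivatives of $F$ at $\theta_e$ are $O(|\la|^s)$, then they are all $O(|\la|^{s-1})$. Starting from $s=B$, we find that they are $O(|\la|^{-\infty})$.

Now $h_{\bar e}=\Phi_eF(\theta_e+\cdot)$. Taylor's formula and \eqref{Sbound} give $\|h_{\bar e}\|=O(|\la|^{-\infty})$. This holds for every $e$, uniformly in $\eps$, and it contradicts $\|h\|=1$ when $\la_0$ is large.

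(b) By Fubini's theorem,
\[
\langle\psi,\mathbf b(y)\rangle=\frac i{4\pi}\sum_{p\in P}\big((\exp_p)_*\mc WF_p^T[\psi]\big)(y).
\]
Here $F_p^T$ is defined like $F_p[\,\cdot\,]$, but with the two angular variables of $S_p$ exchanged. The same exchange turns $A$ into $A^T$. The proof of (a) used no property of $S_p$ except \eqref{Sbound}, which is symmetric in those variables. So it applies here too.
\end{proof}

Fix $\la_*\in\Omega$. Let $\mc O$ be the ring of holomorphic germs at $\la_*$, and $\mc O(\mc H)$ the module of germs with values in $\mc H$. Consider the module of polar parts
\[
\mc N=(J-A)^{-1}\mc O(\mc H)\big/\mc O(\mc H).
\]
By the theorem of Gohberg and Sigal \cite{GS}, invertible holomorphic factors on the left and right reduce $\Id-JA$ to
\[
\operatorname{diag}\big((\la-\la_*)^{k_1},\dots,(\la-\la_*)^{k_l}\big)\oplus\Id ,
\]
and $k_1+\dots+k_l$ is the order of vanishing of $d_\eps$. This order is therefore $\dim\mc N$.

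Multiplication by $J-A$ identifies $\mc N/(\la-\la_*)\mc N$ with the cokernel of $J-A(\la_*)$. By Lemma~\ref{visible}(b), the vectors $\mathbf b(y)$ span that cokernel. By Nakayama's lemma, the classes of $(J-A)^{-1}\mathbf b(y)$, $y\in O$, generate $\mc N$.

Next consider the $\mc O$-linear map sending $h\in\mc N$ to the polar part of $u[h]|_O$. If its kernel were non-zero, it would contain an element $h_0/(\la-\la_*)$ with $h_0\neq0$ and $(J-A(\la_*))h_0=0$. Lemma~\ref{visible}(a) excludes this, so the map is injective.

By \eqref{exact}, $\mc N$ is thus isomorphic to the module generated by the polar parts of $R(\la)(\cdot,y)|_O$, $y\in O$. By \eqref{polar}, each element of this module is determined by its coefficient of $(\la^2-\la_*^2)^{-1}$. By Section~\ref{secmult}, these coefficients are exactly the restrictions to $O$ of the elements of the range of $\Pi$. Hence $\dim\mc N=\operatorname{rank}\Pi$, which proves Proposition~\ref{mult}.

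\end{document}
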